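\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[british]{babel}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bi}{\mathbf{i}}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
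\renewcommand{\themthm}{\Alph{mthm}}

\begin{document}
\title{Exactness of Colmez functors\\ on admissible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be any finite extension of $\Qp$. We show that Breuil's generalization of Colmez' functor is exact on the admissible smooth modulo $p$ representations of $\GL_2(L)$ of Gelfand--Kirillov dimension at most $[L:\Qp]$. If the Whittaker functional is replaced by the generic character of the unipotent radical, then no bound is needed: the resulting functor to multivariable $(\varphi,\Gamma)$-modules is exact on \emph{all} admissible representations. This remains true for $\GL_n(L)$ and any maximal parabolic subgroup. As an application we prove non-vanishing on Hecke eigenspaces in spaces of modulo $p$ automorphic forms, with no hypothesis on the ramification of $L$ or on the local Galois representation.
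\end{abstract}

\section{Introduction}

\subsection{Colmez' functor and its generalizations}

The $p$-adic Langlands correspondence for $\GL_2(\Qp)$ rests on Colmez' functor \cite{Co} from smooth torsion representations to \'etale $(\varphi,\Gamma)$-modules. Its exactness is what carries the correspondence from irreducible objects to extensions and deformations. Schneider and Vign\'eras \cite{SV} extended the construction to split reductive groups. Z\'abr\'adi \cite{Za} proved that the last step of their construction, the reduction along a Whittaker functional $\ell$, is exact on pseudocompact \'etale modules. He offered this as evidence that the whole functor should be exact.

Breuil \cite{Br} then gave a more direct definition, valid over any finite extension $L/\Qp$. The two approaches are compared in \cite{EZ}. We write $V$ for the covariant form of Breuil's functor. It is left exact, and its values are inductive limits of representations of $\Gal(\overline{\mathbb{Q}}_p/\Qp)$. The conjectures of Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} require $V$ to behave like an exact functor on the subquotients of Hecke eigenspaces. As they point out, in general it is not even known when $V(\pi)$ is nonzero.

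\subsection{Earlier results}

Beyond $\GL_2(\Qp)$, exactness was known in two situations. Breuil \cite{Br} proved it for finite length representations built from subquotients of principal series. For $\GL_2(L)$ with $L$ \emph{unramified}, it is proved in \cite{BHHMS} on a category $\mathcal{C}$ defined by an annihilation condition on the graded module of $\pi^\vee$. On $\mathcal{C}$ there is also an exact functor to multivariable $(\varphi,\Gamma)$-modules. It has been computed on Hecke eigenspaces when the local Galois representation is sufficiently generic \cite{BHHMS2,W}.

For ramified $L$, Sorgdrager \cite{So1,So2} introduced a Casimir annihilation condition which holds for Hecke eigenspaces. Like the condition defining $\mathcal{C}$, it bounds the Gelfand--Kirillov dimension by $[L:\Qp]$. Its consequences for dimension and length are the subject of \cite{Zh,DLLM}. For $\GL_n(\Qp)$, finiteness properties of another multivariable functor are proved in \cite{JZ}. To our knowledge, no generalization of Colmez' functor with \'etale values of (pro-)finite rank was known to be exact on all admissible representations, already for $\GL_2(L)$ with $L\neq\Qp$.

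\subsection{Outline of the paper}

The prime $p$ and the field $L$ are arbitrary. Representations are smooth and have coefficients in a finite field of characteristic $p$. We write $\dim\pi$ for the Gelfand--Kirillov dimension.

\begin{mthm}\label{A}
On the category of admissible representations $\pi$ of $\GL_2(L)$ with $\dim\pi\leq[L:\Qp]$, Breuil's functor $V$ is exact and takes finite dimensional values.
\end{mthm}

Now let $N$ be the unipotent radical of a maximal parabolic subgroup of $\GL_n(L)$, with Levi subgroup $T$. Let $N_0$ and $T_0$ be the groups of integral points, and put $d:=\dim_{\Qp}N$. In section \ref{Vchi} we attach a functor $V_\chi$ to each character $\chi$ of $N_0$ with values in a valued field of characteristic $p$. For $n=2$, Breuil's functor belongs to the very special character $(1+\varpi)^\ell$. At the other extreme is the tautological character with values in the field $\mathcal{E}$, the completion of the fraction field of $\Fp[[N_0]]$ for the valuation defined by the maximal ideal. It gives a functor $V_\gen$, whose values correspond to projective limits of \'etale $(\varphi,T_0)$-modules over $\mathcal{E}$. For $\GL_2(\Qp)$ this is Colmez' functor again.

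\begin{mthm}\label{B}
The functor $V_\gen$ is exact on the category of all admissible representations of $\GL_n(L)$. The space $V_\gen(\pi)$ is finite dimensional if $\dim\pi\leq d$, and is zero if $\dim\pi<d$.
\end{mthm}

\begin{mthm}\label{C}
Let $\Omega\neq0$ be an admissible representation of $\GL_n(L)$ which is injective as a smooth representation of $N_0$. Suppose that a commutative ring acts on $\Omega$ by $\GL_n(L)$-endomorphisms, and that each vector is killed by a power of an ideal $\fm$.
\begin{enumerate}[$(i)$]
\item We have $V_\gen(\Omega[\fm])\neq0$. In particular, $\dim\Omega[\fm]\geq d$.
\item If $n=2$ and $\dim\Omega[\fm]\leq[L:\Qp]$, then $V(\Omega[\fm])\neq0$.
\end{enumerate}
\end{mthm}

Part $(i)$ applies to every Hecke eigenspace of a definite unitary group. Together with Sorgdrager's theorem, part $(ii)$ shows for $p>2$ that Breuil's functor is nonzero on the non-Eisenstein eigenspaces of definite quaternion algebras (section \ref{global}).

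Two questions are not settled here. We do not prove that $V$ itself is exact for $\GL_2(L)$ without the bound on the dimension. We also prove nothing about $V$ for $n\geq3$, where our functor belongs to a maximal parabolic subgroup and not to the Borel subgroup.

In section \ref{prel} we spread $\pi^\vee$ out over a disc of characters of $N_0$, adapting the microlocalization of \cite{BHHMS}. The Frobenius contracts the directions transverse to $N$, much as it contracts the ideals $J_n$ in \cite{Za}. In section \ref{generic} we work at the generic point of the disc. There a descending chain condition shows that the module is a limit of \'etale modules of finite rank, however large $\pi$ is. The use of modules over a skew polynomial ring follows Colmez \cite{Co} and Emerton \cite{Em}, and the subspaces generated by a contracting monoid are familiar from \cite{Co,Hu}.

In section \ref{GL2} we pass from the generic point to the centre of the disc, which amounts to showing that there are no poles. For this we view characters of the Lie algebra as Higgs fields on the Fargues--Fontaine curve (cf.\ \cite{Fo}). The guiding analogies come from geometric Langlands theory: the Whittaker functor as a microstalk \cite{FR}, and very stable Higgs bundles \cite{HH}. No result of these three papers is used.

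\section{Preliminaries and notations}\label{prel}

\subsection{Basic notations}

Let $O_L$ be the ring of integers of $L$, let $n=n_1+n_2$ with $n_i\geq1$, and put $G:=\GL_n(L)$. We denote by $N$, $T$ and $\overline N$ the block upper unipotent, block diagonal and block lower unipotent subgroups. Then $N_0\cong\Zp^d$ with $d=n_1n_2[L:\Qp]$. The element $s:=\diag(p\cdot1_{n_1},1_{n_2})$ satisfies $sus^{-1}=u^p$ for $u\in N$. For $j\geq1$ we put
\[
H_j:=1+p^jM_n(O_L)=N_jT_j\overline N_j,
\]
where the factors are the intersections of $H_j$ with $N$, $T$ and $\overline N$.

We regard an admissible representation $\pi$ over a finite field $\mathbb{F}$ as a representation over $\Fp$. Its contragredient $M:=\Hom(\pi,\Fp)$ is finitely generated over the Iwasawa algebra of any open pro-$p$ subgroup. The number $\dim\pi$ is the degree of polynomial growth of the quotients of $M$ by the powers of the maximal ideal of that algebra.

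A Frobenius-semilinear endomorphism $F$ of a finite dimensional vector space is \emph{\'etale} if its image spans the space. We use the following standard facts freely. Fixed vectors that are independent over $\Fp$ are independent over the field. Over a separably closed field $1-F$ is surjective, and the fixed vectors span the space if $F$ is \'etale.

\subsection{The functors $V_\chi$}\label{Vchi}

Let $B$ be an $\Fp$-algebra which is torsion-free and complete with respect to an element $\varpi$, and let $\chi\colon N_0\to B^\times$ be a continuous character. An \emph{eigenfunctional} is a continuous additive map $\lambda$ from $M$ to $B[1/\varpi]$, or to $B[1/\varpi]/\varpi^aB$ with $a\geq0$, such that $\lambda(u\mu)=\chi(u)\lambda(\mu)$ for $u\in N_0$. We put
\begin{equation}\label{F}
(F\lambda)(\mu):=\sum_{u\in N_0/N_0^p}\chi(u)\,\lambda(s^{-1}u^{-1}\mu)^p .
\end{equation}
This is again an eigenfunctional. If $\lambda$ is given modulo $\varpi^a$, then $F\lambda$ is defined modulo $\varpi^{pa}$. We call $\lambda$ \emph{fixed} if $F\lambda=\lambda$.

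Suppose that $\chi$ takes values in the valuation ring $\cF^\circ$ of a complete discretely valued field $\cF$. Let $\mathbf{C}$ be a complete algebraically closed extension of $\cF$. We define $V_\chi(\pi)$ to be the space of fixed eigenfunctionals $M\to\mathbf{C}$. The functor $V_\chi$ is covariant and left exact. Its exactness means that fixed eigenfunctionals extend from $G$-submodules of $M$.

\begin{lem}\label{rigid}
\begin{enumerate}[$(i)$]
\item Reduction modulo $\varpi B$ is a bijection on fixed eigenfunctionals.
\item Each $\lambda\in V_\chi(\pi)$ takes its values in a finite separable extension of $\cF$. In particular, $V_\chi$ is unchanged if $\mathbf{C}$ or $\cF$ is enlarged.
\end{enumerate}
\end{lem}
\begin{proof}
If $\bar\lambda$ is fixed modulo $\varpi$, then the maps $F^j\bar\lambda$, defined modulo $\varpi^{p^j}$, are compatible. Their limit is the unique fixed lift. This proves $(i)$.

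For $(ii)$, the reduction $\bar\lambda$ has finite image. Choose $\mu_1,\dots,\mu_h\in M$ whose images span it, and put $z:=(\lambda(\mu_i))_i$. By \eqref{F} we have $z\equiv Az^{(p)}\bmod\varpi$ for a matrix $A$ over $\cF^\circ$, where $z^{(p)}$ is the vector of $p$th powers. Iterating $z\mapsto Az^{(p)}$ gives an exact solution $z'\equiv z\bmod\varpi$. The system $z'=Az'^{(p)}$ is \'etale, so $z'$ has coordinates in a finite separable extension $\cF'$. Now apply $(i)$ with $B=\cF'^\circ$.
\end{proof}

Our first example is $V_\gen$. Consider the pairs $(t,\tau)$, where $t\in T_0$ and $\tau$ is an automorphism of $\mathcal{E}^\sep$ extending the action of $t$ on $\mathcal{E}$. They act on $V_\gen(\pi)$ by $\lambda\mapsto\tau\circ\lambda\circ t^{-1}$, and this action is smooth by Lemma \ref{rigid}. Fontaine's dictionary turns it into a projective limit of \'etale $(\varphi,T_0)$-modules over $\mathcal{E}$.

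For the second example let $n=2$ and $K:=\Fp((\varpi))$. Let $\ell\colon N=L\to\Qp$ be a multiple of the trace with $\ell(O_L)=\Zp$, and put $\chi_\ell:=(1+\varpi)^\ell$. We recall the description of $V$ from \cite[\S1.2]{BHHMS}, ignoring a normalizing twist. Consider the continuous $\mathbb{F}[[\varpi]]$-linear, $\psi$- and $\Gamma$-equivariant maps $h\colon(\pi^{N_0\cap\ker\ell})^\vee\to D$, where $D$ is an \'etale $(\varphi,\Gamma)$-module of finite rank over $\mathbb{F}((\varpi))$ spanned by the image of $h$. Then $V(\pi)$ is the inductive limit of the spaces $\Hom_{K,\varphi}(D,K^\sep)$.

\begin{lem}\label{compare}
We have $V\cong V_{\chi_\ell}$. Up to isomorphism this functor is the same for all linear forms $\ell$ on $L$ with $\ell(O_L)=\Zp$.
\end{lem}
\begin{proof}
The $\psi$-equivariance of $h$ is the identity
\[
h(\mu)=\sum_{u\in N_0/N_0^p}\chi_\ell(u)\,\varphi\bigl(h(s^{-1}u^{-1}\mu)\bigr).
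\]
So composition with $h$ embeds $V(\pi)$ in $V_{\chi_\ell}(\pi)$. The group $\Gal(\overline{\mathbb{Q}}_p/\Qp)$ acts on $K^\sep$ through the field of norms. Hence it acts on $V_{\chi_\ell}(\pi)$ by $\lambda\mapsto\tau\circ\lambda\circ\diag(a,1)^{-1}$, where $a$ is the value of the cyclotomic character at $\tau$. This action is smooth by Lemma \ref{rigid}. Thus any $\lambda$ lies in a finite stable $\mathbb{F}$-subspace $W$, and the evaluation map $M\to\Hom(W,K^\sep)^{\Gal(K^\sep/K)}$ is a map $h$ through which $\lambda$ factors.

Conjugation by $T$ permutes the nonzero forms $\ell$ transitively. So for the second claim it suffices to show that we may change the lattice $N_0$ while keeping the character $\chi_\ell$ of $N$. If $N_0^p\subseteq N_0'\subseteq N_0$, then the maps
\[
\lambda\mapsto\sum_{u\in N_0/N_0'}\chi_\ell(u)\,\lambda\circ u^{-1},\qquad
\lambda\mapsto\sum_{u\in N_0'/N_0^p}\chi_\ell(u)\,(\lambda\circ s^{-1}u^{-1})^p
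\]
go back and forth between eigenfunctionals for $N_0'$ and for $N_0$. Both composites are $F$, so they are inverse bijections on the fixed ones.
\end{proof}

\subsection{The ring $\cR$}\label{ring}

We return to general $n$. Put $\cO:=\Fp[[\varpi]]$ and $K:=\cO[1/\varpi]$. Fix a continuous character $\chi\colon N_0\to1+\varpi\cO$, an integer $R\geq1$, and a basis $u_1,\dots,u_d$ of $N_0$. Define
\[
S:=\cO\langle Z_1,\dots,Z_d\rangle,\qquad \zeta\colon N_0\to S^\times,\qquad \zeta(u_i):=\chi(u_i)+\varpi^RZ_i .
\]
Let $\cA^\circ$ be the completion of the discrete valuation ring $S_{(\varpi)}$. We write $\cA$ for its fraction field, $\kappa=\Fp(Z)$ for its residue field, and $v$ for valuations, normalized by $v(\varpi)=1$. Viewed in $\cA$, we call $\zeta$ the \emph{Gauss character} attached to $(\chi,R)$. For $\chi=1$ and $R=1$ it induces an isometric embedding $\mathcal{E}\to\cA$, so that $V_\zeta=V_\gen$.

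Choose $m$ so large that
\[
\delta:=p^{m-2}-pdR\geq3,
\]
and put $H:=N_0H_m=N_0T_m\overline N_m$. We assign weights to elements of $\cO[[H]]$ as follows:
\[
\begin{array}{c|c|c|c}
\varpi & u-\chi(u)\quad(u\in N_0) & t-1\quad(t\in T_m) & \bar n-1\quad(\bar n\in\overline N_m)\\ \hline
1 & R & w_T:=p^m-p^{m-2} & w_{\overline N}:=p^m-2p^{m-2}
\end{array}
\]
Let $\Fil^a$ be the closed span of the products of such elements with total weight at least $a$. This filtration defines the topology of $\cO[[H]]$. Let $\cR$ be the $\varpi$-adic completion of
\[
\cR':=\bigcup_{a\geq0}\varpi^{-a}\Fil^a\subseteq\cO[[H]][1/\varpi].
\]
It contains $S$, with $Z_i=(u_i-\chi(u_i))/\varpi^R$. Let $g_j$ run through ordered bases of the uniform groups $T_m$ and $\overline N_m$. We put $y_j:=(g_j-1)/\varpi^{w_j}\in\cR$, where $w_j$ is the weight of $g_j-1$. Finally, we define
\[
\Lambda:=\cR\otimes_{\Fp[[H]]}M,
\]
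and we let $\bar\Lambda$ be its quotient by the $\varpi$-power torsion.

\begin{lem}\label{basic}
\begin{enumerate}[$(i)$]
\item The ring $\cR$ is noetherian, and $\cR/\varpi$ is the polynomial ring $\Fp[Z,y]$. All commutators in $\cR$ lie in $\varpi^\delta\cR$.
\item The functor $\pi\mapsto\Lambda[1/\varpi]$ is exact. The $K$-span of $M$ is dense in $\Lambda[1/\varpi]$, and this Banach space does not depend on $m$.
\item The Krull dimension of $\bar\Lambda/\varpi$ over $\Fp[Z,y]$ is at most $\dim\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
For $u\in N_0$ we have $u^{p^m}-1=(u-1)^{p^m}\in\Fil^{p^m}$. So every element of $H_m$ is $1$ modulo $\Fil^{w_{\overline N}}$. The elements of $H_{2m}$ are $p^m$th powers of elements of $H_m$, hence are $1$ modulo $\Fil^{p^mw_{\overline N}}$. A matrix computation gives
\[
[N_0,T_m]\subseteq N_m,\qquad[N_0,\overline N_m]\subseteq N_mT_mH_{2m},\qquad[H_m,H_m]\subseteq H_{2m}.
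\]
Therefore the commutator of two elements of our table has weight exceeding the sum of their weights by at least $p^{m-2}-R\geq\delta$. The graded ring is thus commutative, and it is generated by the symbols of $\varpi$, $u_i-\chi(u_i)$ and $g_j-1$. The ordered monomials in these elements form a topological basis of $\cO[[H]]$, so the graded ring is a polynomial ring on the symbols. The ring $\cR/\varpi$ is the degree zero part of its localization at $\varpi$. A complete filtered ring with noetherian graded ring has noetherian Rees ring \cite[Ch.~II]{LvO}, and $\cR'$ is a quotient of the Rees ring. This proves $(i)$.

It also shows that $\cR$ is flat over $\cR'$. As $\cR'[1/\varpi]=\cO[[H]][1/\varpi]$, the exactness and the density in $(ii)$ follow. Moreover, $\bar\Lambda$ is the completion of
\[
\bigcup_a\varpi^{-a}\Fil^aM_\cO,\qquad\text{where } M_\cO:=M[[\varpi]].
\]
Passing from $m$ to $m+1$ replaces each $g_j-1$ by its $p$th power and multiplies its weight by $p$. The old graded ring is finite free over the new one. So the two lattices are commensurable, which completes $(ii)$.

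Finally, $\bar\Lambda/\varpi$ is the degree zero part of $(\gr M_\cO)[1/\varpi]$. Comparing growth, $\gr M_\cO$ has dimension $\dim\pi+1$. This gives $(iii)$.
\end{proof}

We put
\[
r(\pi):=\dim_\kappa\bigl(\kappa\otimes_{\Fp[Z]}\bar\Lambda/\varpi\bigr).
\]
By $(iii)$ this is finite if $\dim\pi\leq d$, and zero if $\dim\pi<d$. When it is finite,
\[
D^\circ:=\varprojlim_a\,S_{(\varpi)}\otimes_S\bar\Lambda/\varpi^a
\]
is free of rank $r(\pi)$ over $\cA^\circ$. We call $D:=D^\circ[1/\varpi]$ the \emph{generic fibre}. It depends only on $\Lambda[1/\varpi]$. Using the induced lattices in an exact sequence, we see that $r$ is additive.

\subsection{The Frobenius}

Let $\varphi$ be the $p$th power map of $S$, which is finite free. For an $S$-module $Q$ we put $\Phi Q:=S\otimes_{\varphi,S}Q$, and we write $u\otimes q$ for $\zeta(u)\otimes q$. The $\zeta(u)$, for $u\in N_0/N_0^p$, form a basis of $S[1/\varpi]$ over $K\varphi(S)$, and
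\begin{equation}\label{index}
\varpi^{(p-1)dR}S\subseteq\bigoplus_{u\in N_0/N_0^p}\zeta(u)\,\cO\varphi(S).
\end{equation}
The same holds with $\cA^\circ$ in place of $S$.

\begin{lem}\label{frob}
If $Q$ is an $\cR$-module, then the $S$-module $\Phi Q$ is naturally an $\cR$-module, with
\[
h(1\otimes q)=1\otimes s^{-1}hs\,q\quad(h\in N_0^pH_m),\qquad y_j\Phi Q\subseteq\varpi^\delta\Phi Q .
\]
The formula $\psi(\mu):=\sum_{u\in N_0/N_0^p}u\otimes s^{-1}u^{-1}\mu$, for $\mu\in M$, defines an $\cR$-linear map $\psi\colon\Lambda\to\Phi\Lambda$.
\end{lem}
\begin{proof}
As $\Phi Q=\Phi\cR\otimes_\cR Q$, it suffices to treat the finite free right $\cR$-module $\Phi\cR$. The group $H':=N_0^pH_m$ satisfies $s^{-1}H's\subseteq H$. So it acts on $Q':=\cO\otimes_{\varphi,\cO}\cR$ by the stated formula. Then $H$ acts on the induced module $Q_0:=\bigoplus_uuQ'$. By \eqref{index} this is a lattice in $\Phi\cR$ containing $\varpi^{pdR}\Phi\cR$.

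For $g\in H_m$ we have
\begin{equation}\label{act}
g(u\otimes q)=u\otimes s^{-1}u^{-1}gus\,q .
\end{equation}
Here $s^{-1}u^{-1}gus$ lies in $N_{m-1}T_m\overline N_{m+1}$, so it is $1$ modulo $\varpi^{p^{m-1}}\cR$. Hence $(g-1)Q_0\subseteq\varpi^{p^m}Q_0$, and $(g-1)\Phi\cR\subseteq\varpi^{w_T+\delta}\Phi\cR$. It follows that $\Fil^a$ acts on $\Phi\cR$ by endomorphisms divisible by $\varpi^a$. So the action extends to $\cR$, with the stated bound for $y_j$. The map $\psi$ on $M$ is the usual $H$-linear map to an induced module, and it extends to $\Lambda$ by linearity.
\end{proof}

Let $B$ be a $\varpi$-adically complete and torsion-free $S$-algebra. For an $S$-linear map $\lambda$ from $\Lambda$ to $B[1/\varpi]$, or to a quotient $B[1/\varpi]/\varpi^aB$, we define $F\lambda$ as the composite of $\psi$ with $b\otimes q\mapsto b\lambda(q)^p$. On $M$ this agrees with \eqref{F} for the character $\zeta$.

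\begin{lem}\label{extend}
\begin{enumerate}[$(i)$]
\item If $m$ is large enough, a given eigenfunctional $\bar\lambda\colon M\to\varpi^{-a}B/\varpi B$ extends to an $S$-linear map on $\Lambda$ killing all $y_j\Lambda$.
\item For any $m$, a fixed eigenfunctional $M\to B[1/\varpi]$ extends uniquely to a bounded $S$-linear map on $\Lambda$. The extension is fixed by $F$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $m$ so large that $\delta>pa$ and $\bar\lambda$ is invariant under $H_m$. Then $\cR/\varpi^{a+1}=(S/\varpi^{a+1})[y]$ is commutative. It acts on the target with $y_j=0$. For this action $\bar\lambda$ is $H$-linear, which gives $(i)$.

In $(ii)$ we may enlarge $m$ by Lemma \ref{basic}$(ii)$. Extend the reduction $\bar\lambda$ as in $(i)$. Modulo $\varpi B$, both $\bar\lambda$ and $F\bar\lambda$ kill the $y_j\Lambda$, by Lemma \ref{frob} and $\delta>pa$. They are $S$-linear and agree on $M$, so they are equal. Hence $F^j\bar\lambda$ converges to a fixed map on $\Lambda$. It is the required extension by Lemma \ref{rigid}$(i)$, and it is unique by density.
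\end{proof}

\section{Exactness at a Gauss character}\label{generic}

\subsection{A descending chain condition}

Let $\fp\subset\cR$ be the ideal generated by $\varpi$ and the $y_j$. Since $\delta\geq3$, the ring $\gr_\fp\cR$ is commutative, and it is finitely generated over $\cR/\fp=\Fp[Z]$. The sequence $\varpi,y_1,y_2,\dots$ is centralizing, so $\fp$ has the Artin--Rees property \cite[\S4.2]{MR}. The $S$-module $E:=\cA/\cA^\circ$ is injective. Hence
\[
Q^\dagger:=\varinjlim_N\Hom_S(Q/\fp^NQ,E)
\]
is an exact functor from finitely generated $\cR$-modules to torsion $\cA^\circ$-modules. Each term of the limit has finite length. By Lemma \ref{frob} we have $\fp\Phi\Lambda\subseteq\varpi\Phi\Lambda$, so $F$ acts on $\Lambda^\dagger$.

Call a submodule of $\Lambda^\dagger$ \emph{stable} if it is a sum of submodules $Q^\dagger$, where each $Q$ is an $\cR$-module quotient of some $\Lambda/\fp^N\Lambda$.

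\begin{lem}\label{dcc}
The stable submodules of $\Lambda^\dagger$ satisfy the descending chain condition. If $W$ is stable, then so is its span $\cA^\circ FW$ under $F$.
\end{lem}
\begin{proof}
Filter $\Lambda^\dagger$ by the submodules $(\Lambda/\fp^N\Lambda)^\dagger$. The graded module is the graded $\kappa$-dual of $\kappa\otimes\gr_\fp\Lambda$, which is a noetherian module over $\kappa\otimes\gr_\fp\cR$. For the induced filtration, $\gr(Q^\dagger)$ is the dual of the quotient $\kappa\otimes\gr_\fp Q$. A stable $W$ is a directed union of such $Q^\dagger$. So the annihilator of $\gr W$ is a graded submodule of $\kappa\otimes\gr_\fp\Lambda$. A descending chain of stable submodules therefore has eventually constant graded module, and so it is eventually constant.

If $\fp^N$ kills $Q$, then $\fp^{pN}$ kills $\Phi Q$. Since $\varphi$ is finite free and $\Phi E\cong E$, we have $(\Phi Q)^\dagger=\Phi(Q^\dagger)$. Thus $\cA^\circ F(Q^\dagger)=Q'^\dagger$, where $Q'$ is the image of the $\cR$-linear map $\Lambda\to\Phi\Lambda\to\Phi Q$.
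\end{proof}

A torsion $\cA^\circ$-module is \emph{cofinite} if its $\varpi$-torsion is finite dimensional over $\kappa$. It is then the direct sum of a module of finite length and finitely many copies of $E$.

\begin{pro}\label{locfin}
Every submodule of $\Lambda^\dagger$ of finite length lies in a cofinite submodule $W$ such that $FW\subseteq W$ and $W/\cA^\circ FW$ has finite length.
\end{pro}
\begin{proof}
We may assume that the given submodule is $W_0=(\Lambda/\fp^N\Lambda)^\dagger$. Put $W_j:=\cA^\circ F^jW_0$ and $W:=\sum_{j\geq0}W_j$. By Lemma \ref{dcc} the chain of the sums $\sum_{j\geq i}W_j$ becomes constant. So for some $i<i'$ we have $W_i\subseteq W_{i+1}+\dots+W_{i'}$. This means that $U:=W_i+\dots+W_{i'-1}$ satisfies $U\subseteq\cA^\circ FU$.

The modules $\cA^\circ F^jU$ therefore increase with $j$. If $U$ has $g$ generators, then so has each of them. Over a discrete valuation ring this bounds the dimension of their $\varpi$-torsion by $g$. Hence their union $\sum_{j\geq i}W_j$ is cofinite. It has finite colength in $W$, and it is contained in $\cA^\circ FW$.
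\end{proof}

For a submodule $W\subseteq\Lambda^\dagger$ put $\cT(W):=\Hom_{\cA^\circ}(\cA,W)$. This is the space of $S$-linear maps $\Lambda\to\cA$ all of whose multiples reduce to elements of $W$. On cofinite modules the functor $\cT$ is exact and has finite dimensional values. For $W$ as in Proposition \ref{locfin}, the operator $F$ is \'etale on $\cT(W)$. The fixed vectors of $\cA^\sep\otimes\cT(W)$ restrict injectively to elements of $V_\zeta(\pi)$.

\subsection{Main result}

Theorem \ref{B} is the case $\chi=1$, $R=1$ of the following statement.

\begin{thm}\label{gauss}
For any Gauss character $\zeta$, the functor $V_\zeta$ is exact on admissible representations of $G$. Moreover, $\dim_{\Fp}V_\zeta(\pi)\leq r(\pi)$.
\end{thm}
\begin{proof}
Let $\pi\to\pi''$ be surjective and let $\lambda''\in V_\zeta(\pi'')$. By Lemmas \ref{rigid} and \ref{extend}, we may view $\lambda''$ as a fixed map from $\Lambda''$ to a finite separable extension $\cA'$ of $\cA$. Let $D''$ be the $\cA$-span of its coordinates in a basis of $\cA'$. The $p$th powers of that basis again form a basis. So $F$ preserves $D''$ and is \'etale on it.

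Since $\lambda''=F\lambda''$ and $\psi(\fp^N\Lambda'')\subseteq\varpi^N\Phi\Lambda''$, reduction modulo $\cA^\circ$ maps $D''$ onto a divisible submodule $W''\subseteq\Lambda''^\dagger$. By \'etaleness, any sufficiently large lattice $D_0\subset D''$ satisfies $\cA^\circ FD_0\supseteq\varpi^{-1}D_0$. So $W''$ is generated over $\cA^\circ[F]$ by a submodule of finite length.

By Lemma \ref{basic}$(ii)$, the kernel of $\Lambda''\to\Lambda$ is killed by a power of $\varpi$. Hence the divisible module $W''$ lies in the image of $\Lambda^\dagger$. We lift its finitely many generators and apply Proposition \ref{locfin}. This gives a cofinite $F$-stable submodule $W\subseteq\Lambda^\dagger$ whose image contains $W''$. Then the image of $\cT(W)$ contains $D''$. Thus $D''$ is a quotient of a finite dimensional $F$-stable subspace of $\cT(W)$. Over $\cA^\sep$ the map $1-F$ is surjective on the kernel, so $\lambda''$ lifts to a fixed vector. This proves exactness.

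If $r(\pi)$ is finite, then every element of $V_\zeta(\pi)$ factors through the generic fibre $D$, by Lemma \ref{extend}$(ii)$. This gives the inequality.
\end{proof}

\subsection{Non-vanishing}

\begin{pro}\label{nonzero}
We have $V_\zeta(\pi)\neq0$ if and only if there is a nonzero eigenfunctional $M\to\cA$ for $\zeta$.
\end{pro}
\begin{proof}
In one direction, take a coordinate of an element of $V_\zeta(\pi)$.

Conversely, let $\lambda\colon M\to\cA$ be a nonzero eigenfunctional, and let $v(\lambda)$ be the least valuation of its values. In the sum \eqref{F} for $(F\lambda)(s\mu)$, the term with $u=1$ is $\lambda(\mu)^p$. By \eqref{index} for $\cA^\circ$, it follows that
\[
v(F\lambda)+dR\leq p\,(v(\lambda)+dR).
\]
After scaling we may assume that $v(\lambda)<-dR$, and then $v(F^j\lambda)\to-\infty$. For large $m$, Lemma \ref{extend}$(i)$ extends the reduction of $\lambda$ to an element of $\Lambda^\dagger$. Its iterates under $F$ have unbounded order. So the module $W$ which Proposition \ref{locfin} attaches to it has infinite length. Hence $\cT(W)\neq0$, and $V_\zeta(\pi)\neq0$.
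\end{proof}

\begin{cor}\label{eigen}
For $\Omega$ and $\fm$ as in Theorem \ref{C}, and for any Gauss character $\zeta$, we have $V_\zeta(\Omega[\fm])\neq0$.
\end{cor}
\begin{proof}
The dual of $\Omega$ is a nonzero projective, hence topologically free, $\Fp[[N_0]]$-module. So it surjects onto $\Fp[[N_0]]$, and Proposition \ref{nonzero} gives $V_\zeta(\Omega)\neq0$. An element of this space is determined by its reduction, which involves only finitely many vectors of $\Omega$. It is therefore killed by a power of $\fm$. Hence $V_\zeta(\Omega[\fm])=V_\zeta(\Omega)[\fm]$ is nonzero.
\end{proof}

Together with Theorem \ref{B}, this proves Theorem \ref{C}$(i)$.

\section{Breuil's functor for $\GL_2(L)$}\label{GL2}

In this section $n=2$, so $d=[L:\Qp]$, and $\chi=\chi_\ell$. By Lemma \ref{compare} we may assume that $O_L$ is self-dual under the pairing $\ell(xy)$. We take $R\geq2$; its value will be fixed in Lemma \ref{cone}. We write $\Lambda$ for the torsion-free module $\bar\Lambda$, and we put $\Lambda_k:=\Phi^k\Lambda$. The map $\psi$ gives maps $\Lambda\to\Lambda_1\to\Lambda_2\to\cdots$, which we often omit from the notation.

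\subsection{Characters of the Lie algebra}

Write $\mathfrak{g}=M_2(L)=\mathfrak{n}\oplus\mathfrak{t}\oplus\bar{\mathfrak{n}}$, and use a subscript $0$ for integral matrices. Let $\cP$ be the group algebra of the additive group $\mathfrak{g}$ over the perfect closure of $K$. It is a perfect ring, with basis elements $[Y]$.

We consider continuous characters $x\colon\mathfrak{g}\to1+\fm_{\mathbf{C}}$, for complete algebraically closed fields $\mathbf{C}\supseteq K$. The elements of $\cP$ are functions of $x$. We identify two characters if they induce the same valuation on $\cP$. We regard $\chi$ as the character $Y\mapsto(1+\varpi)^{\ell(Y_{12})}$.

Let $\cU$ be the set of $x$ such that $v(x(Y)-\chi(Y))$ is at least
\[
R\ \text{ on }\mathfrak{n}_0,\qquad 1-p^{-2}\ \text{ on }\mathfrak{t}_0,\qquad 1-2p^{-2}\ \text{ on }\bar{\mathfrak{n}}_0 .
\]
The functions $([\log u_i]-\chi(u_i))/\varpi^R$ and $z_j:=([\log g_j]-1)/\varpi^{w_j}$ identify $\cU$ with the Berkovich unit polydisc over $K$. In particular, $\cU$ is compact. Let $\mathcal{B}$ be the completion of $\cP$ for the supremum norm on $\cU$. It is a perfect Banach algebra with spectrum $\cU$.

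The group $G$ acts by $(gx)(Y)=x(g^{-1}Yg)$, and $N_0$ preserves $\cU$. We define
\[
(\sigma x)(Y):=x(p\,s^{-1}Ys).
\]
Thus $\sigma x$ equals $x$ on $\mathfrak{n}$, equals $x^p$ on $\mathfrak{t}$, and equals $x^{p^2}$ on $\bar{\mathfrak{n}}$. We have $\sigma\cU\subseteq\cU$ and $\sigma u=u^p\sigma$. Put
\[
\cU_k:=\bigcup_{u\in N_0/N_0^{p^k}}u\sigma^k\cU .
\]

\begin{lem}\label{idem}
The sets in this union are disjoint. The characteristic function of $\sigma^k\cU$ is a uniform limit on $\cU_k$ of elements of $\cP$.
\end{lem}
\begin{proof}
Let $b_1,\dots,b_d$ be a $\Zp$-basis of $O_L$, and put $Y_i:=\diag(b_i,0)$. If $u$ has upper right entry $\gamma$, then $u^{-1}Y_iu=Y_i+b_i\gamma E_{12}$. On $u\sigma\cU$ this gives
\[
v\bigl(x(Y_i)-(1+\varpi)^{\ell(b_i\gamma)}\bigr)\geq\min(p-1/p,\,R)\geq3/2 .
\]
So the function $([Y_i]-1)/\varpi$ has the constant residue $\ell(b_i\gamma)\bmod p$ there. By self-duality these residues all vanish if and only if $\gamma\in pO_L$. Therefore
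\[
\omega:=\prod_{i=1}^d\Bigl(1-\bigl(([Y_i]-1)/\varpi\bigr)^{p-1}\Bigr)
\]
satisfies $v(\omega-1)\geq1/2$ on $\sigma\cU$, and $v(\omega)\geq1/2$ on the other $u\sigma\cU$. The powers $\omega^{p^l}$ settle the case $k=1$. If $\omega'$ is an approximation for $k-1$, then $\omega^{p^l}\cdot(\omega'\circ\sigma^{-1})$ with $l$ large is one for $k$.
\end{proof}

The next lemma transfers estimates from the commutative ring $\cP$ to $\cR$. For $g=\sum c_Y[Y]\in\cP$ and $j$ large we put
\[
g^{(j)}:=\sum c_Y^{p^j}\exp(p^jY)\in K[H_m].
\]
Applying \eqref{act} $k$ times, we find in $\Lambda_k[1/\varpi]$, for large $j$,
\begin{equation}\label{act2}
g^{(j)}(u\otimes q)=u\otimes(g\circ u\sigma^k)^{(j-k)}q\qquad(u\in N_0,\ q\in\Lambda).
\end{equation}

\begin{lem}\label{transfer}
Let $\rho\in\mathbb{Z}[1/p]$ and $k\geq0$. If $v(g)\geq\rho$ on $u\sigma^k\cU$, then for all large $j$ we have $g^{(j)}(u\otimes\Lambda)\subseteq\varpi^{\rho p^j}\Lambda_k$. Moreover, for each multi-index $\bi$ and all large $j$, we have $(z^\bi)^{(j)}\equiv y^{p^j\bi}\bmod\varpi\cR$.
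\end{lem}
\begin{proof}
By \eqref{act2} it suffices to show that $v(g)\geq\rho$ on $\cU$ implies $g^{(j)}\in\varpi^{\rho p^j}\cR$. Let $\mathfrak{h}$ be the lattice spanned by the $\log u_i$ and the $\log g_i$. As $(g^p)^{(j)}=g^{(j+1)}$, we may replace $g$ by $\varpi^ag^{p^l}$. So we may assume that $g\in\cO[\mathfrak{h}]$ and $\rho\in\mathbb{Z}$.

The map $Y\mapsto\exp(p^jY)$ on $\mathfrak{h}$ is a homomorphism modulo $H_{2j-1}$. The elements of $H_{2j-1}$ are $1$ modulo $\varpi^{p^{2j-1-m}}\cR$. Hence $g\mapsto g^{(j)}$ induces a continuous ring homomorphism
\[
\cO[[\mathfrak{h}]]\longrightarrow\cR/\varpi^{p^{2j-1-m}}.
\]
It sends the variables $\varpi$, $[\log u_i]-\chi(u_i)$ and $[\log g_i]-1$ to the $p^j$th powers of $\varpi$, $\varpi^RZ_i$ and $\varpi^{w_i}y_i$. The supremum norm on $\cU$ is the Gauss norm, so $g$ lies in the ideal generated by the monomials of weight at least $\rho$. Since $p^{2j-1-m}$ grows faster than $p^j$, the first claim follows. The second follows by applying the same homomorphism to the numerator of $z^\bi$.
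\end{proof}

\begin{cor}\label{dense}
The image of $\psi\colon\Lambda[1/\varpi]\to\Lambda_1[1/\varpi]$ is dense.
\end{cor}
\begin{proof}
Let $\mu\in M$. The term with $u=1$ in $\psi(s\mu)$ is $1\otimes\mu$. With $\omega$ as above, Lemma \ref{transfer} shows that $\psi(\omega^{(j)}s\mu)=\omega^{(j)}\psi(s\mu)$ tends to $1\otimes\mu$. These limits span a dense $S[1/\varpi]$-submodule.
\end{proof}

\subsection{The nilpotent cone}

We need the following facts from \cite[Ch.~1, 4 and 6]{FF}. Let $B^+$ be the completion of $W(\mathbf{C}^\circ)[1/p]$ for the valuations
\[
v_r\Bigl(\sum[a_i]p^i\Bigr)=\min_i\,(v(a_i)+ri),\qquad r>0.
\]
It is a domain, and $x\mapsto\log[x]$ is a $\Qp$-linear bijection from $1+\fm_{\mathbf{C}}$ to $(B^+)^{\varphi=p}$. Put $t:=\log[1+\varpi]$. There is a ring homomorphism $\theta$ from $B^+$ to a field of characteristic zero whose kernel on $(B^+)^{\varphi=p}$ is $\Qp t$.

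\begin{lem}\label{cone}
There is a function $\nu$ on the set of characters, with values in $(0,\infty]$, which has the following properties.
\begin{enumerate}[$(i)$]
\item We have $\nu(u\sigma x)=p\,\nu(x)$ for $u\in N_0$.
\item For each $b>0$ there are finitely many $f_i\in\mathcal{B}$ with $\min(\nu,b)=\min(\min_iv(f_i),b)$ on $\cU$.
\item For a suitable choice of $R\geq2$, every $x\in\cU$ with $\nu(x)\geq R$ lies in $\cU_1$.
\end{enumerate}
\end{lem}
\begin{proof}
For $q=\sum[a_i]p^i\in W(\mathbf{C}^\circ)[1/p]$ put $\nu(q):=\min_{i\leq0}v(a_i)$. The set where $\nu\geq v(c)$ is the additive group $[c]W(\mathbf{C}^\circ)[1/p]+pW(\mathbf{C}^\circ)$. So $\nu$ satisfies the ultrametric inequality. We also have
\[
\nu(\varphi q)=p\,\nu(q),\qquad v_1(q)=\inf_{i\in\mathbb{Z}}\bigl(\nu(p^{-i}q)+i\bigr).
\]
In particular $\nu\geq v_1$. Hence $\nu$ extends by continuity to $B^+$, and the displayed formulas persist. If $\varphi q=p^kq$ with $k\geq1$, then $\nu(p^{kj}q)=p^j\nu(q)$ for all $j\in\mathbb{Z}$. It follows that $\nu(q)>0$, and that $\nu(q)=\infty$ only if $q=0$.

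To a character $x$ we attach the matrix $\mathbf{x}\in M_2(L\otimes_{\Qp}B^+)$ defined by
\[
\mathrm{Tr}_{L/\Qp}\,\mathrm{tr}(\mathbf{x}Y)=\log[x(Y)]\qquad(Y\in\mathfrak{g}).
\]
Let $\nu(x)$ be the minimum of $\nu$ on the coordinates of $\mathrm{tr}\,\mathbf{x}$ and $\det\mathbf{x}$ in a fixed basis of $L$. The action of $G$ conjugates $\mathbf{x}$, and replacing $x$ by $x^p$ replaces $\mathbf{x}$ by $p\mathbf{x}=\varphi(\mathbf{x})$. This gives $(i)$.

The series for $\log[x(Y)]$ converges for $v_1$ uniformly on $\cU$. So each coordinate $q$ is approximated, uniformly on $\cU$ and up to $v_1\geq b$, by an element $q'\in W(\mathcal{B}^\circ)[1/p]$. Then $\min(\nu(q),b)=\min(\nu(q'),b)$. For $(ii)$ we take as $f_i$ the Teichm\"uller coefficients of the $q'$ in degrees at most $0$. In particular, $\nu$ is continuous on $\cU$.

For $(iii)$, suppose first that $x\in\cU$ agrees with $\chi$ on $\mathfrak{n}$ and that $\nu(x)=\infty$. Then
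\[
\mathbf{x}=\begin{pmatrix}a&b\\ c&-a\end{pmatrix},\qquad c\in L^\times t,\qquad a^2=-bc .
\]
Applying $\theta$ gives $\theta(a)^2=0$ in a reduced ring. Hence $a=\gamma c$ for some $\gamma\in L$, and then $b=-\gamma^2c$. This says that $x=u\chi$, where $u\in N$ has upper right entry $\gamma$. We get $x(\diag(y,0))=(1+\varpi)^{\ell(\gamma y)}$. If $\gamma\notin O_L$, then for some $y\in O_L$ this differs from $1$ by an element of valuation at most $1/p<1-p^{-2}$. So $u\in N_0$.

We now indicate the dependence on $R$ by a superscript. Since $\sigma$ and $N_0$ do not change $x|_{\mathfrak{n}}$, we have $\cU_1^{(R)}=\cU^{(R)}\cap\cU_1^{(2)}$. Moreover, $\cU_1^{(2)}$ contains an open neighbourhood $\cU'$ of $N_0\chi$ in $\cU^{(2)}$. The compact sets
\[
\{x\in\cU^{(R)}\setminus\cU':\nu(x)\geq R\}
\]
decrease with $R$, and we have just shown that their intersection is empty. So one of them is empty.
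\end{proof}

From now on $R$ is fixed as in $(iii)$, and $m$ is fixed as in section \ref{ring}.

\subsection{An approximation property}

The following estimate is the key to Theorem \ref{A}. It is important that $c_0$ does not depend on $k$.

\begin{pro}\label{three}
There is a power $c_0$ of $p$ such that for all large $k$, with $P:=p^k$, and for all $j\geq j_0(k)$, we have in $\Lambda_{2k}$
\[
\varpi^{c_0Pp^j}\Lambda_k\subseteq\Lambda+\varpi^{P^2p^j/c_0}\Lambda_{2k}.
\]
\end{pro}
\begin{proof}
\emph{Step 1: functions.} By compactness there is a negative power $c_1$ of $p$ with $\nu\geq c_1$ on $\cU$. For large $k$, Lemma \ref{cone}$(i)$ and $(iii)$ give
\[
\cU_{2k}\subseteq\{\nu\geq c_1P^2\}\subseteq\mathcal{W}:=\{\nu\geq RP\}\subseteq\cU_k,
\]
where all sets are taken inside $\cU$. Put $a:=RP+1$ and $b:=c_1P^2-RP-1$.

Let $h_0\in\cP$ satisfy $v(h_0)\geq0$ on $\sigma^k\cU$. Let $h$ be the function on $\cU_k$ which is $h_0$ on $\sigma^k\cU$ and $0$ elsewhere. We claim that there is $g\in\cP$ with
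\begin{equation}\label{split}
v(g)\geq-a\ \text{ on }\cU,\qquad v(g-h)\geq b\ \text{ on }\cU_{2k}.
\end{equation}
By Lemma \ref{idem} we may replace $h$ by an element of $\cP$ with $v(h)\geq0$ on $\cU_k$. Choose $f_i$ as in Lemma \ref{cone}$(ii)$ for the bound $c_1P^2$. Then $v(f_i)\geq0$ on $\cU$, and $\mathcal{W}$ is the spectrum of the quotient of $\mathcal{B}\langle X_i\rangle$ by the closed ideal generated by the $f_i-\varpi^{RP}X_i$. By the spectral radius formula \cite[Thm.~1.3.1]{Be}, some power $(\varpi h)^{p^l}$ has norm less than $1$ in this quotient. Taking $p^l$th roots, as in \cite[Lemma 6.4]{Sch}, we obtain on $\mathcal{W}$ a convergent expansion
\[
\varpi h=\sum_\alpha c_\alpha\,(f/\varpi^{RP})^\alpha,\qquad c_\alpha\in\mathcal{B}^\circ,\quad\alpha_i\in p^{-l}\mathbb{Z}_{\geq0}.
\]
Let $\varpi g$ be the finite sum of the terms with $|\alpha|<1$. These terms have valuation at least $-RP$ on $\cU$. The other terms have valuation at least $c_1P^2-RP$ on $\cU_{2k}$. Approximating $g$ by an element of $\cP$, we get \eqref{split}.

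\emph{Step 2: special elements of $\Lambda_k$.} Let $\bi$ be one of the finitely many multi-indices with $|\bi|<b$. Apply Step 1 to $h_0:=z^\bi\circ\sigma^{-k}$. For $\mu\in M$ put
\[
\xi:=1\otimes(z^\bi)^{(j-k)}\mu=h_0^{(j)}(1\otimes\mu)\in\Lambda_k,
\]
where the equality is \eqref{act2}. The image of $s^k\mu$ in $\Lambda_{2k}$ is
\[
\sum_{u\in N_0/N_0^{P^2}}u\otimes s^{-2k}u^{-1}s^k\mu .
\]
The terms with $u\in N_0^P$ add up to the image of $1\otimes\mu\in\Lambda_k$. On $u\sigma^{2k}\cU$ the function $h$ equals $h_0$ if $u\in N_0^P$, and equals $0$ otherwise. So \eqref{split} and Lemma \ref{transfer} give, for large $j$ independent of $\mu$,
\[
g^{(j)}s^k\mu\in\varpi^{-ap^j}\Lambda,\qquad\xi-g^{(j)}s^k\mu\in\varpi^{bp^j}\Lambda_{2k}.
\]

\emph{Step 3: all of $\Lambda_k$.} Put $l:=j-k$. By Lemma \ref{transfer}, for large $j$ the ring $\cR$ is topologically spanned over $S$ by elements of two kinds:
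\begin{itemize}
\item the $y^{\bi}$ with $|\bi|\geq bp^l$;
\item the $(z^\bi)^{(l)}y^{\bi'}$ with $|\bi|<b$ and all entries of $\bi'$ less than $p^l$.
\end{itemize}
For the first kind, $1\otimes y^\bi\mu$ maps into $\varpi^{bp^j}\Lambda_{2k}$ by Lemma \ref{frob}. For the second kind, note that there are $3d$ variables $y_j$, of weight less than $p^m$. So $y^{\bi'}M\subseteq\varpi^{-3dp^{m+l}}M_\cO$. Up to the factor $\varpi^{-3dp^{m+j}}$ we are thus reduced to the elements $\xi$ of Step 2. Altogether,
\[
\Lambda_k\subseteq\varpi^{-(a+3dp^m)p^j}\Lambda+\varpi^{(b-3dp^m)p^j}\Lambda_{2k}.
\]
For large $k$ this gives the statement with any power $c_0\geq\max(R+2,1/c_1)$ of $p$.
\end{proof}

\subsection{Bounding denominators}

We now assume that $\dim\pi\leq d$. Put $r:=r(\pi)$, and let $D$ be the generic fibre.

\begin{lem}\label{etale}
The map $\psi\colon D\to\Phi D$ is bijective. There are $e_1,\dots,e_r\in\Lambda$ giving a basis of $D^\circ$, and $g_0\in S\setminus\varpi S$, such that
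\[
g_0\Lambda\subseteq\sum Se_i+\varpi\Lambda.
\]
\end{lem}
\begin{proof}
By Corollary \ref{dense} the map $\psi$ is surjective, hence bijective. As $\psi(y^\bi\Lambda)\subseteq\varpi^{|\bi|}\Lambda_1$, it follows that $y^\bi\Lambda$ maps into $\varpi D^\circ$ when $|\bi|$ is large. So the image of $\Lambda/\varpi$ in $D^\circ/\varpi$ is finitely generated over $\Fp[Z]$. The kernel of $\Lambda/\varpi\to D^\circ/\varpi$ is torsion over $\Fp[Z]$ and finitely generated over $\Fp[Z,y]$. So it is killed by a single nonzero polynomial in $Z$. The statement follows.
\end{proof}

Let $\cF$ be a complete discretely valued field with a homomorphism $S\to\cF^\circ$ which is continuous and injective on $\cO$. A \emph{target} is a finite dimensional $\cF$-vector space $D'$ with a Frobenius-semilinear map $\varphi_{D'}$ and a bounded $S$-linear map $\iota\colon\Lambda\to D'$. We require that $\iota$ be the composite of $\psi$ with $b\otimes q\mapsto b\,\varphi_{D'}(\iota q)$. The generic fibre is a target, with $\varphi_D(x):=\psi^{-1}(1\otimes x)$.

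Given a target, put $I:=\iota(\Lambda)$ and $I_k:=S\varphi_{D'}^k(I)$. Choose a lattice $D'^\circ\supseteq I$ and an integer $\tau\geq0$ with $\varphi_{D'}(D'^\circ)\subseteq\varpi^{-\tau}D'^\circ$. In the next lemma the implied constants do not depend on $b$.

\begin{lem}\label{denom}
Let $\epsilon>0$. There is $k\geq1$ such that the following hold for all integers $b\geq1$.
\begin{enumerate}[$(i)$]
\item We have $\varpi^\alpha I_k\subseteq I+\varpi^bD'^\circ$ for some $\alpha=O(b^\epsilon)$.
\item There is $G_b\in S$, whose reduction is a nonzero polynomial of degree $O(b^\epsilon)$, such that $G_bI\subseteq\sum_{i=1}^rS\iota(e_i)+\varpi^bD'^\circ$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $k$ as in Proposition \ref{three} with $P\geq2c_0^2$. Let $\alpha(b)\geq0$ be the least integer for which the inclusion in $(i)$ holds. Applying $\varphi_{D'}^k$ to that inclusion gives
\[
\varpi^{P\alpha(b)}I_{2k}\subseteq I_k+\varpi^{P(b-\tau)}D'^\circ .
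\]
Let $j\geq j_0(k)$ be minimal with $P^2p^j/c_0>2P\alpha(b)$, and put $a:=c_0Pp^j$. Then $P^2p^j/c_0>a+P\alpha(b)$. Proposition \ref{three} now gives
\[
\varpi^aI_k\subseteq I+\varpi^{a+1}I_k+\varpi^{P(b-\tau)}D'^\circ .
\]
Since $I_k$ is bounded, iterating this inclusion removes the middle term. By the minimality of $j$ we conclude that
\[
\alpha(P(b-\tau))\leq a\leq\max\bigl(c_0Pp^{j_0(k)},\;2pc_0^2\,\alpha(b)\bigr).
\]
The function $\alpha$ is non-decreasing, so $\alpha(b)=O(b^{\epsilon'})$ with $\epsilon'=\log(2pc_0^2)/\log(P/2)$. We choose $k$ so large that $3d\epsilon'\leq\epsilon$. This proves $(i)$.

If $|\bi|>\alpha(b)$, then Lemma \ref{frob} gives
\[
\iota(y^\bi\Lambda)\subseteq\varpi^{|\bi|}I_k\subseteq\varpi I+\varpi^bD'^\circ.
\]
Consider the $S$-module
\[
Q:=(I+\varpi^bD'^\circ)\Big/\Bigl(\sum S\iota(e_i)+\varpi^bD'^\circ\Bigr).
\]
It is killed by $\varpi^b$. By the inclusion above it has $N=O((1+\alpha(b))^{3d})=O(b^\epsilon)$ generators, namely the images of the $y^\bi\mu$ with $|\bi|\leq\alpha(b)$ and $\mu$ in a fixed finite generating set of $\Lambda$. By Lemma \ref{etale} we have $g_0Q\subseteq\varpi Q$. So $Q$ is killed by $G_b:=\det(g_0-\varpi A)$ for some $A\in M_N(S)$, and $G_b\equiv g_0^N\bmod\varpi$.
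\end{proof}

\begin{pro}\label{finite}
The image $I$ of $\Lambda$ in $D$ is contained in a finitely generated $S$-submodule of $I[1/\varpi]$.
\end{pro}
\begin{proof}
Apply Lemma \ref{denom} to $D$ with $\epsilon=1/4$, and put $P:=p^k$. For $a\in\cA^\times$ let $\langle a\rangle\in\kappa^\times$ be the residue of $\varpi^{-v(a)}a$. We take determinants in the basis $e_i$.

Let $x\in I^r$ satisfy $0\leq v(\det x)<b$. By Lemma \ref{denom}$(ii)$ we have $G_b^r\det x\in S+\varpi^b\cA^\circ$. Hence
\begin{equation}\label{poles}
\text{the denominator of }\langle\det x\rangle\text{ has degree }O(b^{1/4}).
\end{equation}

Now fix $x\in I^r$ with $\det x\neq0$, let $i$ be large, and put $b:=P^{2i}$. Let $\alpha=O(P^{i/2})$ be as in Lemma \ref{denom}$(i)$. Apply $\varphi_D^{kl}$ to that inclusion for $0\leq l<i$ and compose the results. This gives
\[
\varpi^{P^i\alpha}I_{ki}\subseteq I+\varpi^{b-\tau}D^\circ .
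\]
So there is $x'\in I^r$ congruent to $\varpi^{P^i\alpha}\varphi_D^{ki}(x)$ modulo $\varpi^{b-\tau}$. With $\Delta:=\det(\varphi_D^k(e_1),\dots,\varphi_D^k(e_r))\neq0$ we have
\[
\det\varphi_D^{ki}(x)=(\det x)^{P^i}\Delta^{(P^i-1)/(P-1)}.
\]
After multiplication by $\varpi^{rP^i\alpha}$ this has valuation $O(P^{3i/2})$, which is less than $b-\tau$ for large $i$. Therefore
\[
\langle\det x'\rangle=\langle\det x\rangle^{P^i}\langle\Delta\rangle^{(P^i-1)/(P-1)}.
\]
By \eqref{poles} the denominator of this fraction has degree $O(P^{i/2})$. Letting $i\to\infty$, we see that $\langle\det x\rangle^{P-1}\langle\Delta\rangle$ is a polynomial. So if $g_1$ is the numerator of $\langle\Delta\rangle$, then $g_1\langle\det x\rangle$ is a polynomial for every such $x$.

Each coordinate of an element of $I$ is such a determinant, or is zero. Hence the reduction of $I':=I[1/\varpi]\cap D^\circ$ is a submodule of $g_1^{-1}\Fp[Z]^r$, and so it is finitely generated. Since $S$ is complete and $D^\circ$ is separated, lifts of its generators generate $I'$ over $S$.
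\end{proof}

\subsection{Main result}

\begin{thm}\label{formula}
If $\pi$ is an admissible representation of $\GL_2(L)$ with $\dim\pi\leq[L:\Qp]$, then $\dim_{\Fp}V(\pi)=r(\pi)$.
\end{thm}
\begin{proof}
By Proposition \ref{finite}, the module $\mathcal{M}:=I[1/\varpi]$ is finitely generated over $K\langle Z\rangle$, and $I$ is bounded in it. It spans $D$. So its fibre $\mathcal{M}_0:=\mathcal{M}/(Z_1,\dots,Z_d)\mathcal{M}$ is a finite dimensional $K$-vector space of dimension at least $r$. The induced map $\psi\colon\mathcal{M}_0\to K\otimes_{\varphi,K}\mathcal{M}_0$ is surjective by Corollary \ref{dense}, hence bijective. Thus $F$ is \'etale on $\Hom_K(\mathcal{M}_0,K^\sep)$. Its fixed vectors restrict injectively to $M$, and they give elements of $V_\chi(\pi)$. This shows that $\dim_{\Fp}V(\pi)\geq r$.

Suppose that $\lambda_0,\dots,\lambda_r\in V_\chi(\pi)$ are independent over $\Fp$. They take values in $\varpi^{-a}K'^\circ$, for some finite extension $K'/K$ and some $a\geq0$. Choose $R'>\max(pa,R)$. Let $\zeta'$ be the Gauss character attached to $(\chi,R')$, with values in $\cA'$, and put $\cF:=K'\cA'$. Then $\zeta'\equiv\chi\bmod\varpi^{R'}$. So the reductions of the $\lambda_i$ are fixed eigenfunctionals for $\zeta'$ as well. By Lemma \ref{rigid}$(i)$ they lift to independent elements of $V_{\zeta'}(\pi)$.

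The ring $\cF^\circ$ is an $S$-algebra through $Z_i\mapsto\varpi^{R'-R}Z_i'$, where the $Z_i'$ are the variables of $\cA'$. By Lemma \ref{extend}$(ii)$ the lifts define a target $\iota\colon\Lambda\to\cF^{r+1}$. They are independent over $\cF$, so there is $x\in\iota(\Lambda)^{r+1}$ with $\det x\neq0$. By Lemma \ref{denom}$(ii)$, the vectors $G_bx_i$ lie in a subspace of dimension at most $r$, up to errors of valuation $b-O(1)$. Hence in $\cF$ we have
\[
(r+1)\,v(G_b)\geq b-O(1).
\]
On the other hand, $G_b$ has a unit coefficient in degree $O(b^\epsilon)$. So $v(G_b)=O(b^\epsilon)$ in $\cF$. For $\epsilon<1$ and large $b$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The functor $V$ is left exact, and by Theorem \ref{formula} its dimension is finite and additive in short exact sequences. So it is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}$(ii)$]
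Let $\zeta$ be the Gauss character attached to $(\chi_\ell,R)$. By Corollary \ref{eigen} we have $V_\zeta(\Omega[\fm])\neq0$. So $r(\Omega[\fm])>0$ by Theorem \ref{gauss}, and we conclude by Theorem \ref{formula}.
\end{proof}

\subsection{Hecke eigenspaces}\label{global}

Consider a unitary group over a totally real field which is compact at infinity and is $\GL_n(L)$ at a place above $p$. Alternatively, consider a totally definite quaternion algebra which is split at such a place, and fix a central character. We fix the level at all other places and take modulo $p$ automorphic forms of infinite level at the chosen place. They form an admissible representation of $\GL_n(L)$, with $n=2$ in the second case.

The group $N_0$ acts freely on the underlying profinite double coset space (taken modulo the centre in the second case), because it is torsion-free and the stabilizers are finite. So the space of forms is injective over $N_0$. The same holds for its localization $\Omega$ at a maximal ideal $\fm$ of the Hecke algebra, which is a direct summand. Theorem \ref{C} therefore applies whenever $\Omega\neq0$. Taking $n_1=\lfloor n/2\rfloor$, we obtain the following with no hypothesis on $\fm$.

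\begin{cor}
Every nonzero Hecke eigenspace $\Omega[\fm]$ as above satisfies $V_\gen(\Omega[\fm])\neq0$ and $\dim\Omega[\fm]\geq\lfloor n^2/4\rfloor\,[L:\Qp]$.
\end{cor}

In the quaternionic case, suppose that $p>2$ and that the global Galois representation attached to $\fm$ is absolutely irreducible. Sorgdrager shows that such eigenspaces satisfy the Casimir condition \cite[proof of Thm.~5.3.1]{So2} (see also \cite[\S1]{DLLM}). This condition implies $\dim\Omega[\fm]\leq[L:\Qp]$ \cite[Cor.~1.2]{Zh}. Theorems \ref{A} and \ref{C} now give the following.

\begin{cor}
For the nonzero eigenspaces in Sorgdrager's setting, the Galois representation $V(\Omega[\fm])$ is nonzero and finite dimensional, and $V$ is exact on the subquotients of $\Omega[\fm]$. This holds for every $L$, ramified or not, and for every restriction of the Galois representation to $\Gal(\overline L/L)$.
\end{cor}

\begin{thebibliography}{BHHMS2}

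\bibitem[Be]{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Br]{Br} C.~Breuil, Induction parabolique et $(\varphi,\Gamma)$-modules, \emph{Algebra Number Theory} 9 (2015), 2241--2291.

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$, \emph{Mem. Amer. Math. Soc.} 315 (2025), no.~1598.

\bibitem[BHHMS2]{BHHMS2} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, Multivariable $(\varphi,\mathcal{O}_K^\times)$-modules and local-global compatibility, arXiv:2211.00438.

\bibitem[Co]{Co} P.~Colmez, Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules, \emph{Ast\'erisque} 330 (2010), 281--509.

\bibitem[DLLM]{DLLM} A.~Dotto, D.~Le, B.~V.~Le Hung, S.~Morra, A note on finite length for $\GL_2$, arXiv:2611.20896.

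\bibitem[Em]{Em} M.~Emerton, On a class of coherent rings, with applications to the smooth representation theory of $\GL_2(\Qp)$ in characteristic $p$, preprint, 2008.

\bibitem[EZ]{EZ} M.~Erd\'elyi, G.~Z\'abr\'adi, Links between generalized Montr\'eal-functors, arXiv:1412.5778.

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, Non-vanishing of geometric Whittaker coefficients for reductive groups, arXiv:2207.02955.

\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, \emph{Ast\'erisque} 406 (2018).

\bibitem[Fo]{Fo} H.~L.~Fong, Higgs bundles on the Fargues--Fontaine curve, arXiv:2606.06092.

\bibitem[HH]{HH} T.~Hausel, N.~Hitchin, Very stable Higgs bundles, equivariant multiplicity and mirror symmetry, \emph{Invent. Math.} 228 (2022), 893--989.

\bibitem[Hu]{Hu} Y.~Hu, Diagrammes canoniques et repr\'esentations modulo $p$ de $\GL_2(F)$, \emph{J. Inst. Math. Jussieu} 11 (2012), 67--118.

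\bibitem[JZ]{JZ} G.~Jakov\'ac, G.~Z\'abr\'adi, Finiteness properties of generalized Montr\'eal functors with applications to mod $p$ representations of $\GL_n(\Qp)$, arXiv:2501.18396.

\bibitem[LvO]{LvO} H.~Li, F.~van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[MR]{MR} J.~C.~McConnell, J.~C.~Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem[SV]{SV} P.~Schneider, M.-F.~Vign\'eras, A functor from smooth $o$-torsion representations to $(\varphi,\Gamma)$-modules, in: \emph{On certain $L$-functions}, Clay Math. Proc. 13 (2011), 525--601.

\bibitem[Sch]{Sch} P.~Scholze, Perfectoid spaces, \emph{Publ. Math. IH\'ES} 116 (2012), 245--313.

\bibitem[So1]{So1} R.~Sorgdrager, Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units, arXiv:2602.08856.

\bibitem[So2]{So2} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026.

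\bibitem[W]{W} Y.~Wang, Lubin--Tate and multivariable $(\varphi,\mathcal{O}_K^\times)$-modules in dimension 2, arXiv:2404.00396.

\bibitem[Za]{Za} G.~Z\'abr\'adi, Exactness of the reduction on \'etale modules, \emph{J. Algebra} 331 (2011), 400--415.

\bibitem[Zh]{Zh} J.~Zhao, Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations, with an appendix by Y.~Hu, arXiv:2611.04350.

\end{thebibliography}
\end{document}
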